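\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\II}{\mathbb I}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
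\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Partial weight one in ordinary families]{Hilbert modular forms of partial weight one in ordinary families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field and let $p$ be a prime. We consider the classical points of partial weight one in $p$-adic families of Hilbert modular forms over $F$. Ghate and Vatsal showed that a Hida family over $\Q$ with infinitely many classical points of weight one has complex multiplication, and Stubley proposed that the same is true in partial weight one. We prove this for the families in which the weight moves at the places of weight one. There is no hypothesis on $p$, on its ramification in $F$ or on the residual representation. If exactly one of the weights is one and $F_\p=\Q_p$, we deduce that only finitely many non-CM newforms of that weight and of level dividing $\n\p^\infty$ are not supercuspidal at $\p$.
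\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a totally real field of degree $d\geqslant2$. By a \emph{form} we mean a cuspidal automorphic representation $\pi$ of $\GL_2(\A_F)$ with central character of finite order, generated by a holomorphic Hilbert newform. Its weight $k=(k_\tau)$ is indexed by the embeddings $\tau\colon F\to\R$. Throughout the paper all $k_\tau$ are odd. The form has \emph{partial weight one} if some, but not all, of the $k_\tau$ are equal to $1$. It is \emph{CM} if $\pi\cong\pi\otimes\eta$ for a non-trivial quadratic character $\eta$.

Forms of partial weight one do not occur in Betti cohomology, and their Galois representations have infinite image. The non-CM ones seem to be very rare. The first examples were found by Moy and Specter \cite{MS} over $\Q(\sqrt5)$.

For elliptic modular forms, Ghate and Vatsal \cite{GV} proved that a Hida family with infinitely many classical specializations of weight one is CM. Stubley \cite{Stubley,StubleyThesis}, on a suggestion of Calegari, took up the corresponding problem over $F$.

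\begin{question}[cf.\ \cite{Stubley}]\label{question}
Suppose that a one-parameter $p$-adic family of ordinary Hilbert modular forms has infinitely many classical specializations of a given partial weight one. Is the family CM?
\end{question}

Balasubramanyam, Ghate and Vatsal \cite{BGV} treated parallel weight one. Their method, like that of \cite{GV}, needs Galois representations with finite image. Zhao's theorem on local indecomposability \cite{Zhao} concerns parallel weight two, which the families below do not meet. Stubley \cite{Stubley} gave a second proof of the theorem of Ghate and Vatsal, based on Hida's work on Hecke fields \cite{Hida11,Hida14}. He indicated how it might apply in partial weight one, conditionally on a suitable Hida theory. See also \cite{DH} for eigenvarieties in which only some of the weights vary.

\subsection{Finiteness of non-CM forms}
We identify $\CC$ with an algebraic closure of the completion of $\Q_p^{\rm ur}$. Then every $\tau$ induces a prime of $F$ above $p$. Let $\Sigma$ be a set of primes above $p$, let $I$ be the set of embeddings which induce a prime in $\Sigma$ and let $J$ be the set of the remaining embeddings. We assume that $I$ and $J$ are non-empty and that
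\begin{equation}\label{eqweight}
k_\tau=1\ \text{ for }\tau\in I,\qquad k_\tau\geqslant3\ \text{ for }\tau\in J.
\end{equation}
If $p$ splits completely in $F$, then every partial weight one is of this shape for some $\Sigma$. Put $F_\Sigma=\prod_{\p\in\Sigma}F_\p$ and $\cO_\Sigma=\prod_{\p\in\Sigma}\cO_{F_\p}$, and let $N(a)=\prod_{\tau\in I}\tau(a)$ be the norm from $F_\Sigma$ to $\Q_p$.

Let $\pi$ have central character $\omega$. A \emph{refinement} of $\pi$ is a character $\chi$ of $F_\Sigma^\times$ such that $\pi_\p$ embeds in the normalized induction of $\chi_\p\otimes\omega_\p\chi_\p^{-1}$ for every $\p\in\Sigma$. A refinement exists if and only if no $\pi_\p$ with $\p\in\Sigma$ is supercuspidal. The restriction of $\chi$ to $\cO_\Sigma^\times$ is the position of $(\pi,\chi)$ in the weight space.

\begin{theorem}\label{thmmain}
Fix a weight $k$ as in \eqref{eqweight}, an ideal $\n$ prime to $\Sigma$ and a character $\omega$. Let $\cR$ be the set of pairs $(\pi,\chi)$, where $\pi$ is a form of weight $k$ and central character $\omega$ whose conductor away from $\Sigma$ divides $\n$, and $\chi$ is a refinement of $\pi$. Then:
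\begin{enumerate}
\item the fibers of the map $(\pi,\chi)\mapsto\chi|_{\cO_\Sigma^\times}$ on $\cR$ have bounded cardinality;
\item there are finitely many elements $u_j\in\cO_\Sigma^\times$, with $N(u_j)$ of infinite order, such that every $(\pi,\chi)\in\cR$ with $\pi$ non-CM satisfies $\chi(u_j)=1$ for some $j$.
\end{enumerate}
\end{theorem}

Thus the non-CM points are not Zariski dense in the weight space, nor in any curve along which the weights at $I$ move in parallel. By a \emph{one-parameter family} we mean a domain $\II$ which is a finite extension of $\Z_p[[T]]$, together with elements $a_v\in\II$ for $v\nmid p\n$ and a character $\kappa=\chi_0\cdot(\kappa_0\circ N)\colon\cO_\Sigma^\times\to\II^\times$, where $\chi_0$ has finite order and $\kappa_0$ is a continuous character of $\Z_p^\times$. It \emph{specializes} to $(\pi,\chi)\in\cR$ if some continuous homomorphism $\II\to\overline\Z_p$ sends the $a_v$ to the Hecke eigenvalues of $\pi$ and $\kappa$ to $\chi|_{\cO_\Sigma^\times}$. For these families Question \ref{question} has a positive answer.

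\begin{corollary}\label{corfamily}
If a one-parameter family specializes to infinitely many elements of $\cR$, then it is CM: there is a non-trivial quadratic character $\eta$ such that $a_v=0$ whenever $\eta(v)=-1$.
\end{corollary}

When there is a single place of weight one, as is always the case for real quadratic $F$, we obtain a statement which does not mention families.

\begin{theorem}\label{thmfinite}
Suppose that $k_\tau=1$ for exactly one $\tau$. Let $\p$ be a prime with $F_\p=\Q_p$ and let $\n$ be a non-zero ideal. Then there are only finitely many non-CM forms of weight $k$ and of conductor dividing $\n\p^\infty$ which are not supercuspidal at $\p$.
\end{theorem}

We do not treat the forms which are supercuspidal at a prime of $\Sigma$, nor the families in which one of the weights stays equal to one.

\subsection{Notation}
We write $|\cdot|_p$ for the $p$-adic absolute value on $\CC$ and $\cO_\CC$ for its valuation ring. Let $\cO\subset\overline\Z_p\subset\cO_\CC$ be the ring of integers of a finite extension of $\Q_p$ which contains every $\tau(F)$ and the values of $\omega$. We enlarge it when needed. Denote by $\A_f$ the finite adeles of $F$, by $q_v$ the norm of a prime $v$ and by $a_v(\pi)$ the sum of the Satake parameters of $\pi_v$. Put
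\[
X=1+p^2\cO_\Sigma,\qquad \Lambda=\cO[[X]],\qquad \Delta=\cO_\Sigma\cap F_\Sigma^\times,\qquad b_{a,x}=\mat ax01,
\]
and $q_a=\#(\cO_\Sigma/a)$ for $a\in\Delta$. Let $\cH$ be the commutative $\Lambda$-algebra generated by symbols $T_v$ for $v\nmid p\n$ and $U_a$ for $a\in\Delta$, with the relations $U_aU_{a'}=U_{aa'}$ and $U_x=[x]$ for $x\in X$. A \emph{point} of an algebra finite over an Iwasawa algebra is a continuous $\cO$-algebra homomorphism to $\overline\Z_p$.

Write $k_\tau=2h_\tau+1$. The $h_\tau$ with $\tau\in J$ are fixed once and for all. We say that a form has \emph{type} $n\geqslant0$ if it has these weights at $J$, has $h_\tau=n$ for all $\tau\in I$ and has central character $\omega$. Let $K(r)\subset\GL_2(\widehat\cO_F)$ be the group of matrices congruent to $1$ modulo $\n$ and to $\mat1*01$ modulo $p^r\cO_\Sigma$. Here $r\geqslant2$ is always so large that $\omega$ is trivial on $1+p^r\cO_\Sigma$. Put
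\[
S_n(r)=\bigoplus_{\pi\text{ of type }n}\bigl(\pi_f\otimes|\det|^{1/2}\bigr)^{K(r)}.
\]
This is an $\cH$-module, where $T_v$ is the usual double coset operator and $U_a=N(a)^n\sum_{x\bmod a}b_{a,x}$. Let $\cR_n$ be the set of pairs $(\pi,\chi)$, where $\pi$ contributes to some $S_n(r)$ and $\chi$ is a refinement. We have $\cR\subseteq\cR_0$. The Kirillov model shows that the systems of eigenvalues in $\bigcup_rS_n(r)$ which do not vanish on $U_p$ are exactly
\[
\lambda_{\pi,\chi}\colon\quad T_v\mapsto a_v(\pi),\quad U_a\mapsto N(a)^n\chi(a),\qquad(\pi,\chi)\in\cR_n.
\]
The system $\lambda_{\pi,\chi}$ determines $(\pi,\chi)$ by strong multiplicity one. We write $e=\lim U_p^{j!}$ for the ordinary projector.

We use the following standard facts about a form $\pi$ with refinement $\chi$.
\begin{itemize}
\item[(F1)] For $\sigma\in{\rm Aut}(\CC)$ there is a form $\pi^\sigma$ such that $\pi_f^\sigma\otimes|\det|^{1/2}$ is the $\sigma$-conjugate of $\pi_f\otimes|\det|^{1/2}$. Its weight is $(k_{\sigma^{-1}\tau})$, it has $a_v(\pi^\sigma)=\sigma a_v(\pi)$, and $\sigma\chi$ is a refinement of it. If $h=\max h_\tau$, then $q_v^ha_v(\pi)$ and $q_a^h\chi(a)$ are algebraic integers. See \cite[\S2]{Shimura} and \cite{BHR}. (For $\chi(a)$, twist by a character of finite order so that $\chi$ becomes unramified and appears in the Euler factor.)
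\item[(F2)] By unitarity, $|a_v(\pi)|\leqslant2q_v^{1/2}$, $|\chi(a)|\leqslant q_a^{1/2}$ and $\overline{a_v(\pi)}=\omega(v)^{-1}a_v(\pi)$.
\item[(F3)] If all $h_\tau\geqslant1$, there is an irreducible representation $\rho_\pi\colon G_F\to\GL_2(\overline\Q_p)$ with Hodge--Tate weights $\pm h_\tau$ at $\tau$, whose trace and determinant at ${\rm Frob}_v$ are $a_v(\pi)$ and $\omega(v)$ for almost all $v$ \cite{BR,Taylor}. If $\pi$ is non-CM, the projective image is neither finite, nor in a Borel subgroup, nor in the normalizer of a torus. So it is Zariski dense in $\PGL_2$.
\end{itemize}

\subsection{Outline of the proof of Theorem \ref{thmmain}}
A quadratic base change allows us to assume that $d$ and $|J|$ are even. In section \ref{sechida} we recall the ordinary Hecke algebra $\TT$ of the forms of type $n\geqslant1$, which is finite over $\Lambda$. In section \ref{seccongruences} we show that every element of $\cR_0$ is a point of $\TT$ (Proposition \ref{propcongruence}). On the Hilbert modular variety the Hasse invariant at $\Sigma$ is not a section of an ample bundle. It becomes one on the Shimura variety of the quaternion algebra ramified at $J$, so we work there. Part (1) of the theorem follows.

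For part (2) we begin as Stubley \cite{Stubley} does over $\Q$. Part (1) bounds the degrees of the Hecke fields over $\Q(\mu_{p^\infty})$. The sum of a Hecke eigenvalue over its conjugates is then a sum of boundedly many roots of unity. By section \ref{secroots}, this forces the corresponding sum in type $n$ and character $\epsilon$ to have the shape
\begin{equation}\label{eqoutline}
\sum_jc_j\beta_j^n\epsilon(s_j).
\end{equation}
Stubley concludes with Hida's characterization of CM families, which does not cover our families. We argue directly. The $\beta_j$ turn out to be Weil numbers in one fixed finite extension of $\Q(\mu_{p^\infty})$, and these can be counted as in \cite{Hida11}. Hence the sums \eqref{eqoutline} satisfy linear recurrences in $n$ of bounded order. This gives an algebraic relation between Galois representations of different weights, which is impossible for non-CM forms.

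\section{Ordinary families}\label{sechida}
The following is Hida's theory \cite{Hida89}, applied only at the primes of $\Sigma$. We include the proof because we need it without restrictions on $p$ or on the level.

\begin{proposition}\label{prophida}
Assume that $d$ is even. There is a quotient $\TT$ of $\cH$, finite over $\Lambda$ and with $U_p\in\TT^\times$, such that for every $n\geqslant1$:
\begin{enumerate}
\item $\cH$ acts on every $eS_n(r)$ through $\TT$;
\item every point of $\TT$ whose restriction to $X$ is $N^n$ times a character of finite order is equal to $\lambda_{\pi,\chi}$ for some $(\pi,\chi)\in\cR_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D$ be the totally definite quaternion algebra over $F$ which is split at all finite places. Put $V_n=\bigotimes_\tau\Sym^{2h_\tau-1}(\cO^2)\otimes\det^{-h_\tau}$ and let $V^J$ be the product of the factors with $\tau\in J$. Let $\xi(z)=\omega(z)|z|N_{F/\Q}(z_p)$. For an $\cO$-module $A$ let $M_n(r,A)$ be the module of functions
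\[
\phi\colon D^\times\backslash\GL_2(\A_f)\to V_n\otimes A,\qquad
\phi(gzk)=\xi(z)k_p^{-1}\phi(g)\quad(z\in\A_f^\times,\ k\in K(r)).
\]
It is an $\cH$-module with $U_a\phi(g)=\sum_{x\bmod a}N(a)^nb_{a,x}\phi(gb_{a,x})$. The Jacquet--Langlands correspondence gives $M_n(r,\cO)\otimes\CC\cong S_n(r)$. Define $M(r,A)$ in the same way with $V^J$ in place of $V_n$ and with $U_a\phi(g)=\sum_x\phi(gb_{a,x})$. Denote by $M_n(A)$ and $M(A)$ the unions over $r$. We make two observations.

(a) If $\phi\in M_n(A)$ satisfies $U_x\phi=N(x)^n\phi$ for all $x\equiv1\bmod p^r$, then $U_p^j\phi\in M_n(r,A)$ for large $j$. Indeed, $\phi$ is equivariant under the upper triangular part of $K(r)$ at $\Sigma$, and the identity
\[
\mat10c1b_{p,x}=b_{p,\,x/(1+cx)}\mat{(1+cx)^{-1}}0{cp}{1+cx}
\]
shows that each application of $U_p$ lowers the level in the bottom left entry by one, down to $r$. The same holds for $\phi\in M(\cO/p)$.

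(b) Let $e_1,e_2$ be the standard basis. The coefficient of $\bigotimes_{\tau\in I}e_2^{2n-1}$ defines an $\cH$-linear map $M_n(\cO/p^m)\to M(\cO/p^m)$. In the other direction, send $\phi$ to
\[
g\mapsto\sum_{x\bmod p^m}\ \bigotimes_{\tau\in I}(\tau(x)e_1+e_2)^{2n-1}\otimes\phi(gb_{p^m,x}).
\]
Both composites are $U_p^m$. So the first map induces $eM_n(\cO/p^m)\cong eM(\cO/p^m)$.

Let $\mathbf M$ be the Pontryagin dual of $\varinjlim_meM(p^{-m}\cO/\cO)$. By (a) the module $eM(\cO/p)^X$ is finite, so $\mathbf M$ is finite over $\Lambda$ by Nakayama's lemma. Let $\TT$ be the image of $\cH$ in ${\rm End}_\Lambda(\mathbf M)$. It is finite over $\Lambda$, and $U_p$ is a unit because it is bijective on $\mathbf M$. By (b),
\[
eM_n(r,\cO)\subseteq\varprojlim_meM_n(\cO/p^m)\cong\Hom_{\cO}^{\rm cont}(\mathbf M,\cO),
\]
which proves (1).

Let $\lambda$ be as in (2). We may assume that it takes values in $\cO$. Since $\mathbf M$ is a faithful finite $\TT$-module, $\mathbf M\otimes_{\TT,\lambda}\cO[1/p]\neq0$. Hence there is a non-zero $\lambda$-eigenvector $(\phi_m)$ in $\varprojlim eM_n(\cO/p^m)$. Choose $r$ so that $\lambda(U_x)=N(x)^n$ for $x\equiv1\bmod p^r$. By (a) every $\phi_m$ lies in $M_n(r,\cO/p^m)$. So $(\phi_m)$ is an eigenvector in $M_n(r,\cO)$.
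\end{proof}

\section{Congruences}\label{seccongruences}
The first main step towards Theorem \ref{thmmain} is to put the forms of type $0$ in these families.

\begin{proposition}\label{propcongruence}
Assume that $d$ and $|J|$ are even. For every $(\pi,\chi)\in\cR_0$ the homomorphism $\lambda_{\pi,\chi}$ factors through $\TT$.
\end{proposition}

We will multiply by lifts of powers of a Hasse invariant, in the manner of Deligne and Serre (see \cite{Kassaei} for Shimura curves). We first need a $p$-adic norm on holomorphic forms.

Let $B$ be the quaternion algebra over $F$ ramified exactly at $J$. Denote by $B^+$ and $B^1$ the groups of elements whose reduced norm is totally positive, respectively $1$. Choose an imaginary quadratic field $E_0\subset\CC$ in which $p=\wp\bar\wp$ splits, where $\wp$ lies under the maximal ideal of $\cO_\CC$. Embed $E=F\otimes E_0$ in $B$ and choose a maximal order $\cO_B\supset\cO_E$. Identify $\widehat\cO_B$ with $M_2(\widehat\cO_F)$ so that the idempotent of $\cO_E\otimes\Z_p$ belonging to $\wp$ is $\mat1000$. Let $\mathfrak H$ be the upper half-plane and put $Y=\mathfrak H^I\times\GL_2(\A_f)$.

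Right multiplication by $E_0\otimes\R$ makes $B\otimes_{F,\tau}\R$ a complex vector space. We identify it with $\CC^2$ so that the matrix $\gamma_\tau$ of left multiplication by $\gamma\in B$ is real for $\tau\in I$. For $y=(z,g)\in Y$ we give $B\otimes\R$ the following complex structure. For $\tau\in J$ it is $i$. For $\tau\in I$ it is $-i$ on the line through $(z_\tau,1)$ and $i$ on the line through $(\bar z_\tau,1)$. Put
\[
A_y=(B\otimes\R)/(B\cap g\widehat\cO_B).
\]
This complex torus has an action of $\cO_E$. The part of $\Lie\,A_y$ on which $E_0$ acts through its inclusion in $\CC$ is $\mathfrak l=\bigoplus\mathfrak l_\tau$. We have $\mathfrak l_\tau=\CC^2$ for $\tau\in J$, and $(x_1,x_2)\mapsto x_1-z_\tau x_2$ identifies $\mathfrak l_\tau$ with $\CC$ for $\tau\in I$. We call this the \emph{complex frame} of $\mathfrak l$.

Let $L\subset(\cO_F\otimes\Z_p)^2$ be the submodule which is $\cO_\Sigma e_1$ at $\Sigma$ and everything at the other primes above $p$. Multiplication by $g_p$ is an embedding $\theta_y$ of $L$ in the $\wp$-adic Tate module of $A_y$.

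Fix $g$. For $\vartheta\in E^\times$ with $\bar\vartheta=-\vartheta$, the form $\Psi(v,v')=\Tr_{F/\Q}{\rm Trd}(v\vartheta\bar v')$ is alternating and $B^1$-invariant. At each $\tau$ it is definite with respect to the complex structures above. We choose $\vartheta$ so that $\Psi$ is a polarization of $A_{(z,g)}$ of degree prime to $p$. Fix an integer $m\geqslant3$ prime to $p$ with $mp^r\in\n$ for large $r$. For $y\in\mathfrak H^I\times g\,{\rm SL}_2(\A_f)\GL_2(\widehat\cO_F)$ we write $\underline A_y$ for $A_y$ together with its $\cO_E$-action, the polarization $\Psi$, its level $m$ structure and $\theta_y$.

Such objects, with $\theta$ taken modulo $p^r$ for some $r\geqslant0$, have a fine moduli space over $\CC$. The $\underline A_{(z,g)}$ form one connected component $\Sh_r=\Gamma_r\backslash\mathfrak H^I$ of it \cite[\S5, \S8]{Kottwitz}. An $E$-linear isometry of level $m$ has as its determinant a root of unity congruent to $1$ modulo $m$. So $\Gamma_r$ is the group of $\gamma\in B^1$ for which $g^{-1}\gamma g$ is integral, is congruent to $1$ modulo $m$ and fixes $L/p^r$ pointwise. The variety $\Sh_r$ is projective because $B$ is a division algebra.

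We say that $y$ is \emph{ordinary} if $A_y$ has good ordinary reduction over $\cO_\CC$ and $\theta_y(L)$ is the Tate module of the connected part $\cG^0$ of $\cG=A_y[\wp^\infty]$. We trivialize $\Z_p(1)$ once and for all. Then $\theta_y$ identifies $\cG^0$ with $L\otimes\mu_{p^\infty}$, and hence $\Lie\,\cG$ with $L\otimes\cO_\CC$. This gives the \emph{$p$-adic frame} of $\mathfrak l=\Lie\,\cG\otimes\CC$. Let
\[
\Omega(y)\in\prod_{\tau\in I}\CC^\times\times\prod_{\tau\in J}\GL_2(\CC)
\]
be the matrix of the $p$-adic frame in the complex frame. The set $Y^{\ord}$ of ordinary points is stable under $\gamma\in B^+$ on the left, and on the right under those $b\in\GL_2(\A_f)$ with $b_\Sigma=\mat a*0*$. Write $j(\gamma_\tau,z_\tau)$ for the usual factor $cz+d$. The $p$-adic frame is functorial for isogenies, so
\begin{equation}\label{eqOmega}
\begin{aligned}
\Omega_\tau(\gamma yb)&=\det(\gamma_\tau)\,j(\gamma_\tau,z_\tau)^{-1}\,\Omega_\tau(y)\,\tau(a)&&(\tau\in I),\\
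\Omega_\tau(\gamma yb)&=\gamma_\tau\,\Omega_\tau(y)\,\tau(b_p)&&(\tau\in J).
\end{aligned}
\end{equation}

Let $W=\bigotimes_{\tau\in J}\Sym^{2h_\tau-1}(\CC^2)\otimes\det^{1-h_\tau}$. Let $\mathcal A_n$ be the space of functions $f\colon Y\to W$ which are holomorphic in $z$, are right invariant under some $K(r)$, have central character $\omega|\cdot|^{-1}$ and satisfy
\[
f(\gamma y)=\prod_{\tau\in I}j(\gamma_\tau,z_\tau)^{2n+1}\det(\gamma_\tau)^{-n}\cdot W(\gamma)f(y)\qquad(\gamma\in B^+).
\]
By the Jacquet--Langlands correspondence these functions realize the representations $\pi_f\otimes|\det|^{-1/2}$ with $\pi$ of type $n$. This includes $n=0$, since $B$ is split at $I$. So $\mathcal A_n\cong\bigcup_rS_n(r)$ as $\cH$-modules, provided that we divide the operators $T_v$ and $U_a$ on $\mathcal A_n$ by $q_v$ and $q_a$. For $f\in\mathcal A_n$ and $y=(z,g)\in Y^{\ord}$ define
\[
\hat f(y)=N(\det g_\Sigma)^{-n-1}\prod_{\tau\in I}\Omega_\tau(y)^{2n+1}\cdot W(\Omega(y))^{-1}f(y).
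\]
For large $r$ the function $f(\cdot,g)$ is a section on $\Sh_r$ of a vector bundle built from $\mathfrak l$, and it is algebraic by GAGA. Up to the factor $N(\det g_\Sigma)^{-n-1}$, the vector $\hat f(y)$ is the value of this section in the $p$-adic frame. By \eqref{eqOmega}, $\hat f$ is left $B^+$-invariant and
\begin{equation}\label{eqHecke}
\widehat{T_vf}(y)=q_v^{-1}\sum_b\hat f(yb),\qquad
\widehat{U_af}(y)=q_a^{-1}\sum_{x\bmod a}\hat f(yb_{a,x}),
\end{equation}
where $b$ runs over the usual coset representatives at $v$. These formulas do not depend on $n$. So $\cH$ acts on the space $\mathcal V$ spanned by all $\hat f$, for all $n\geqslant0$. Fix a basis of $W$ and let $\|\phi\|$ be the supremum over $Y^{\ord}$ of the $p$-adic absolute values of the coordinates of $\phi\in\mathcal V$.

\begin{lemma}\label{lemmamodel}
The variety $\Sh_0$ has a proper flat model $\mathcal X$, over a complete discrete valuation ring $R\subset\cO_\CC$, to which the universal object $A$ extends. Let $\cG_\Sigma$ be the $\Sigma$-part of $\cG=A[\wp^\infty]$. Then $\mathcal L=\det(\Lie\,\cG_\Sigma)^{-1}$ is ample on $\mathcal X$.
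\end{lemma}

\begin{proof}
The moduli scheme of polarized abelian schemes with $\cO_E$-action and level $m$ structure is finite over a Siegel moduli scheme \cite[\S5]{Kottwitz}. So $\det(\Lie\,A)^{-1}$ is ample on it \cite[Ch.~IX]{MB}. Choose $R$, with residue field $\overline{\mathbb F}_p$, so that $\Sh_0$ is defined over $R[1/p]$, and let $\mathcal X$ be the closure of $\Sh_0$ in this moduli scheme.

Consider a point of $\Sh_0$ over a complete discretely valued field, with semistable reduction. If the reduction had a non-zero toric part, its rational character group would be a non-zero $E$-vector space. Then every embedding of $E$ would occur in the Lie algebra. But only one of the two embeddings above $\tau\in J$ occurs. So the reduction is good and $\mathcal X$ is proper.

On the special fiber, the Hodge filtration shows that the determinant of the $\wp$-part of $H^1_{\rm dR}(A)$ is $\mathcal N=\det(\Lie\,\cG)^{-1}\otimes\det(\Lie\,\cG^\vee)$. The conjugate filtration shows that it is also $\mathcal N^p$. So $\mathcal N^{p-1}$ is trivial. The part of $\cG$ away from $\Sigma$ has dimension equal to its height, so it is multiplicative and the determinant of its Lie algebra also has trivial $(p-1)$-st power. Since $A[p^\infty]=\cG\times\cG^\vee$, we get $\det(\Lie\,A)^{1-p}\cong\mathcal L^{2(p-1)}$ on the special fiber. Thus $\mathcal L$ is ample on the special fiber, and hence on $\mathcal X$.
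\end{proof}

\begin{lemma}\label{lemmanorm}
If $f\in\mathcal A_n$ is non-zero, then $0<\|\hat f\|<\infty$.
\end{lemma}

\begin{proof}
For finiteness it is enough to consider the ordinary points in $\mathfrak H^I\times gK(r)$ for finitely many $g$. The vector bundle in which $f(\cdot,g)$ takes values is a direct summand of a tensor product of copies of $\mathfrak l$ and of its dual. The corresponding tensor product for $\Lie\,\cG$ is a vector bundle on the normalization of $\mathcal X$ in $\Sh_r$, and $p^jf(\cdot,g)$ is a section of it for some $j$. The $p$-adic frame comes from an isomorphism $L\otimes\cO_\CC\cong\Lie\,\cG$, so $\hat f$ is bounded.

Write $B=E\oplus E'$ as an $E$-bimodule. At $\tau\in I$ the two summands give complex conjugate non-real lines in $\CC^2$. After multiplying both on the left by a suitable element of $B^\times$, the second one gives the lines through $(z^0_\tau,1)$ with $z^0\in\mathfrak H^I$. Then $A_{(z^0,g)}$ is isogenous to a product of two abelian varieties with CM by $E$. The first CM type consists of the embeddings which induce $\wp$. The second consists of those over $J$ which induce $\wp$ and those over $I$ which induce $\bar\wp$. In both cases membership in the type depends only on the induced prime of $E$. By the Shimura--Taniyama formula the reduction is ordinary, and the Tate module of $\cG^0$ has the same ranks as $L$. So there is $g^0\in\GL_2(F_\Sigma)$ such that $(z^0,g)$ is ordinary whenever $g_\Sigma=g^0$. By weak approximation the $B^+$-translates of these points are dense in $Y$. Therefore $\hat f=0$ implies $f=0$.
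\end{proof}

\begin{lemma}\label{lemmaintegral}
We have $\|t\phi\|\leqslant\|\phi\|$ for all $t\in\cH$ and $\phi\in\mathcal V$.
\end{lemma}

\begin{proof}
For $T_v$ and for $\cO[X]$ this is clear from \eqref{eqHecke}. It follows for $\Lambda$ by continuity, since $\phi$ is a finite sum of eigenvectors of $X$. It remains to treat $U_a$. As $b_{a,x}=b_{a,0}b_{1,x/a}$, we have to bound
\begin{equation}\label{eqaverage}
q_a^{-1}\sum_{u\in a^{-1}\cO_\Sigma/\cO_\Sigma}\phi(yb_{1,u})
\end{equation}
by $\|\phi\|$, for every $y=(z,g)\in Y^{\ord}$. Choose $r$ large enough for all the forms which make up $\phi$. Let $K'$ be the group of $k\in\GL_2(\widehat\cO_F)$ with $k\equiv1\bmod mp^r$ and $\det k_\Sigma=1$.

By Serre--Tate theory \cite{Katz}, deforming the reduction of $A_y$ with its endomorphisms and polarization is the same as deforming the reduction of $\cG$ with its $\cO_F$-action. The \'etale quotient of $\cG$ has Tate module free of rank one over $\cO_\Sigma$. So the deformation space is the formal torus $\mathcal T=\cO_\Sigma\otimes_{\Z_p}\widehat{\mathbb G}_m$, which we write additively. The level $m$ structure and the isomorphism $\cG^0\cong L\otimes\mu_{p^\infty}$ extend uniquely to every deformation. We obtain objects $\underline A(s)$ for $s\in\mathcal T(\cO_\CC)$, with $\underline A_y=\underline A(s_0)$, say.

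The universal deformation is algebraic, and the ring $\cO(\mathcal T)\otimes_R\CC$ is a domain. So its spectrum maps to the component $\Sh_r$. Pulling back our sections and using the $p$-adic frame, we get $\Phi\in\cO(\mathcal T)\otimes_RW$ such that
\begin{equation}\label{eqPhi}
\Phi(s)=\phi(y')\quad\text{whenever }y'\in\mathfrak H^I\times gK'\text{ and }\underline A_{y'}\cong\underline A(s).
\end{equation}
Such a $y'$ exists for every $s$. Indeed, $\underline A(s)$ is isomorphic to some $\underline A_{(z',g)}$ when $\theta$ is taken modulo $p^r$, and $\theta$ can then be matched exactly by an element of $K'$. The supremum of a bounded power series on the open polydisc is the supremum of its coefficients. Hence the coefficients of $\Phi$ are bounded by $\|\phi\|$.

Let $\zeta\in\mathcal T[a]$. The quotient of $\cG(s)$ by $\cG^0[a]$ has Serre--Tate parameter $as$, so it is the same for $s_0$ and $s_0+\zeta$. Hence the identity of the special fiber lifts to a quasi-isogeny $A(s_0+\zeta)\to A(s_0)$ which respects all the structures. It carries the $\wp$-adic Tate module to a lattice which has the same connected and \'etale parts as that of $A_y$, and the same sum with $a^{-1}\theta_y(L)$. This is the lattice of $yb_{1,u}$ for a unique $u\in a^{-1}\cO_\Sigma/\cO_\Sigma$. The $\bar\wp$-adic lattices then agree by duality. So $\underline A(s_0+\zeta)\cong\underline A_{yb_{1,u}}$. If $\zeta$ and $\zeta'$ give the same $u$, then the identity of the special fiber lifts to an isomorphism, so $\zeta=\zeta'$. Both sets have $q_a$ elements, so $\zeta\mapsto u$ is a bijection.

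By strong approximation $gb_{1,u}\in B^1gK'$. So \eqref{eqPhi} gives $\phi(yb_{1,u})=\Phi(s_0+\zeta)$, and \eqref{eqaverage} is the average of $\Phi$ over $s_0+\mathcal T[a]$. View $\Phi$ as a bounded measure on the character group of $\mathcal T$. Averaging over $\mathcal T[a]$ restricts this measure to an open subgroup, which does not increase its norm.
\end{proof}

Put $\Theta(y)=N(\det g_\Sigma)^{-1}\prod_{\tau\in I}\Omega_\tau(y)^2$ and $\mathcal K=\A_f^\times\GL_2(\widehat\cO_F)$.

\begin{lemma}\label{lemmahasse}
For every $\delta>0$ there are $n\geqslant1$ and a right $\mathcal K$-invariant function $H\colon Y\to\CC$, holomorphic in $z$, such that $|\Theta^nH-1|_p\leqslant\delta$ on $Y^{\ord}$ and
\[
H(\gamma y)=\prod_{\tau\in I}j(\gamma_\tau,z_\tau)^{2n}\det(\gamma_\tau)^{-n}\cdot H(y)\qquad(\gamma\in B^+).
\]
\end{lemma}

\begin{proof}
Fix $g$. The Hasse invariant of $\cG_\Sigma$ is a section of $\mathcal L^{p-1}$ on the special fiber of $\mathcal X$. By Lemma \ref{lemmamodel} some power of it lifts to a section of $\mathcal L^{2l}$ on $\mathcal X$, with $p-1$ dividing $l$. In the complex frame this section is a holomorphic function $H_0$ on $\mathfrak H^I$. The Hasse invariant of a power of $\mu_{p^\infty}$ is $1$ in the standard basis of the Lie algebra. Moreover $N(\det k_\Sigma)^l\equiv1\bmod p$ for $k\in\GL_2(\widehat\cO_F)$, and $\Theta$ is invariant under $\A_f^\times$. So, after scaling $H_0$ by a constant, there is $\delta_0<1$ with
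\[
|\Theta(y)^lH_0(z)-1|_p\leqslant\delta_0\quad\text{for all ordinary }y\in\mathfrak H^I\times g\mathcal K.
\]
By \eqref{eqOmega} the translates of $H_0$ under $B^+\cap g\mathcal Kg^{-1}$ satisfy the same inequality. The subgroup $F^\times\Gamma_0$ has finite index in this group. The product of the translates over the cosets defines a function on $B^+(\mathfrak H^I\times g\mathcal K)$ with the required properties for $\delta_0$. Finitely many such sets partition $Y$. We take powers to make the weights equal, and then a large $p$-power to reach $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propcongruence}]
Let $f\in\mathcal A_0$ be an eigenvector for $\lambda=\lambda_{\pi,\chi}$. By Lemmas \ref{lemmanorm} and \ref{lemmaintegral} we have $|\chi(a)|_p\leqslant1$ for $a\in\Delta$. If $\pi_\p$ were special for some $\p\in\Sigma$, then $\chi(\varpi_\p)^2=\omega(\varpi_\p)q_\p^{-1}$ for a uniformizer $\varpi_\p$, which is not integral. So every $\pi_\p$ is a principal series and $\omega\chi^{-1}$ is a refinement too. Applying the same bound to it, we get $|\lambda(U_p)|_p=1$.

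Let $t$ be in the kernel of $\cH\to\TT$. Take $\delta>0$ and $H$ as in Lemma \ref{lemmahasse}. Then $fH\in\mathcal A_n$ and $\widehat{fH}=\Theta^nH\hat f$. By Proposition \ref{prophida}, $t$ kills $eS_n(r)$, and $U_p$ is topologically nilpotent on $(1-e)S_n(r)$. So $\|U_p^jt\widehat{fH}\|\to0$ as $j\to\infty$. By Lemma \ref{lemmaintegral},
\[
|\lambda(t)|_p\|\hat f\|=\|U_p^jt\hat f\|\leqslant\max\bigl(\|U_p^jt\widehat{fH}\|,\ \delta\|\hat f\|\bigr).
\]
Thus $|\lambda(t)|_p\leqslant\delta$ for every $\delta>0$, and $\lambda(t)=0$.
\end{proof}

\section{Sums of roots of unity}\label{secroots}
Let $Z$ be a free $\Z_p$-module of finite rank. Put $\Lambda_Z=\cO[[Z]]$ and $Z_\Q=Z\otimes\Q_p$. Let $\widehat Z$ be the group of characters of $Z$ of finite order. A subset of $\widehat Z$ is \emph{Zariski dense} if no non-zero element of $\Lambda_Z$ vanishes on it. The union of the rings $\cO'[[p^{-j}Z]]$, over all $j$ and all finite extensions $\cO'$ of $\cO$, is a domain integral over $\Lambda_Z$. Denote by $\overline\Lambda_Z$ its integral closure in an algebraic closure of its field of fractions.

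The second main step is the following rigidity statement. For $Z$ of rank one it is due to Stubley \cite{Stubley}.

\begin{proposition}\label{proprigid}
Let $\II\subset\overline\Lambda_Z$ be a finite $\Lambda_Z$-algebra. Let $\mathcal P$ be a set of points of $\II$ whose restrictions to $Z$ form a Zariski dense subset of $\widehat Z$. Let $\KK$ be a finite extension of $\Q(\mu_{p^\infty})$ and let $A\in\II$. Assume that the numbers $P(A)$, $P\in\mathcal P$, lie in $\KK$, have a common denominator and have uniformly bounded conjugates. Then $A$ is a finite sum
\[
A=\sum_jc_j[s_j],\qquad c_j\in\overline\Q_p,\quad s_j\in w^{-1}Z,
\]
where the integer $w\geqslant1$ depends only on $\II$.
\end{proposition}

We need two lemmas. The first is a weak form of a theorem of Loxton \cite{Loxton}. We prove it by applying Parseval's identity to integral Fourier coefficients, as is done for characters of $p$-adic groups in \cite{Fraczyk} and \cite[\S4]{Szumowicz}.

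\begin{lemma}\label{lemmaloxton}
Let $\mathcal B\subset\KK$ be a set of numbers with a common denominator and uniformly bounded conjugates. There are an integer $l$ and a finite set $\mathcal C\subset\KK$ such that every element of $\mathcal B$ is of the form $\sum_{j=1}^lc_j\zeta_j$ with $c_j\in\mathcal C$ and $\zeta_j\in\mu_{p^\infty}$.
\end{lemma}

\begin{proof}
The coordinates of $\alpha$ in a basis of $\KK$ over $\Q(\mu_{p^\infty})$ are the traces of $\alpha$ against the dual basis. So we may assume that $\mathcal B\subset\Z[\mu_{p^\infty}]$. Let $\alpha\in\Z[\zeta]$ with $\zeta$ of order $p^{r+1}$, and write $\alpha=\sum_{0\leqslant i<p^r}c_i\zeta^i$ with $c_i\in\Z[\mu_p]$. The trace of $\zeta^i$ to $\Q(\mu_p)$ vanishes for $0<|i|<p^r$. So the mean of $|\sigma\alpha|^2$ over all embeddings $\sigma$ is
\[
\frac1{p-1}\sum_i\Tr_{\Q(\mu_p)/\Q}(c_i\bar c_i).
\]
Each non-zero $c_i$ contributes a positive integer to this sum. Hence boundedly many $c_i$ are non-zero, and they lie in a finite set.
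\end{proof}

A \emph{flat} in $\widehat Z$ is a coset of a divisible subgroup, that is, of the character group of a torsion-free quotient of $Z$. A proper flat is not Zariski dense.

\begin{lemma}[Monsky {\cite[\S2]{Monsky}}, see also \cite{Serban}]\label{lemmamonsky}
The set of zeros in $\widehat Z$ of an element of $\Lambda_Z$ is a finite union of flats.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{proprigid}]
By Lemma \ref{lemmaloxton}, after shrinking $\mathcal P$ we have $P(A)=\sum_{j=1}^lc_j\zeta_j(P)$ with $c_j$ independent of $P$. Let $Q$ be the minimal polynomial of $A$. It has coefficients in $\Lambda_Z$. Let $e_1,\dots,e_l$ be the standard basis of $\Z_p^l$ and consider
\[
Q\Bigl(\sum_jc_j[e_j]\Bigr)\in\cO'[[Z\times\Z_p^l]][1/p]
\]
for a suitable $\cO'$. It vanishes at every $(P|_Z,(\zeta_j(P))_j)$. By Lemma \ref{lemmamonsky} its zeros in $\widehat Z\times\mu_{p^\infty}^l$ form finitely many flats. The image of a flat in $\widehat Z$ is a flat, so one of them maps onto $\widehat Z$. This flat contains a point $(1,(\zeta_j^0)_j)$. A surjection between divisible groups of finite corank has a section up to a power of $p$. Hence there are $r\geqslant0$ and $t_j\in Z$ such that the flat contains
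\[
\bigl(\epsilon^{p^r},(\zeta^0_j\epsilon(t_j))_j\bigr)\quad\text{for all }\epsilon\in\widehat Z.
\]
Put $A'=\sum_jc_j\zeta_j^0[p^{-r}t_j]$. Then $Q(A')$ is killed by every character of $p^{-r}Z$ of finite order, so it is zero. Therefore $A$ is conjugate to $A'$ over $\Lambda_Z$. An automorphism over $\Lambda_Z$ preserves $\overline\Q_p$ and multiplies each $[s]$, $s\in Z_\Q$, by a root of unity. So $A$ is a finite linear combination of elements $[s]$.

The twist of $A$ by any character of $Z_\Q/Z$ is again a root of $Q$. So every $s$ which occurs in $A$ has order at most $\deg Q$ in $Z_\Q/Z$. We can take for $w$ the factorial of the rank of $\II$.
\end{proof}

\section{Proof of Theorem \ref{thmmain}}
We first reduce to the case where $d$ and $|J|$ are even. Let $F'$ be a totally real quadratic extension of $F$ and let $\Sigma'$ be the set of primes above $\Sigma$. Let $(\pi,\chi)\in\cR$. The form $\pi$ is not induced from $F'$, since it is a discrete series at the places of $J$. So its base change $\pi'$ is cuspidal. It has bounded conductor away from $\Sigma'$ and it has the refinement $\chi\circ N_{F'/F}$. The resulting map on pairs has fibers of size at most $2^{1+|\Sigma|}$. If $\pi$ is non-CM, its adjoint lift to $\GL_3$ is cuspidal \cite{GJ} and stays cuspidal under quadratic base change \cite{AC}, so $\pi'$ is non-CM. Thus the theorem over $F'$ implies the theorem over $F$, with $u_j=N_{F'/F}(u_j')$.

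From now on $d$ and $|J|$ are even. By Proposition \ref{propcongruence} the elements of $\cR_0$ are distinct points of the finite $\Lambda$-algebra $\TT$. So the number of $(\pi,\chi)\in\cR_0$ with a given $\chi|_X$ is bounded. This proves part (1).

Call a subset of $\widehat X$ \emph{thin} if it is covered by finitely many sets $\{\epsilon:\epsilon(u)=1\}$ with $u\in X$ and $N(u)\neq1$. The group $N(X)\subseteq1+p^2\Z_p$ is torsion-free. So part (2) follows if the set $\mathcal E$ of all $\chi|_X$, with $(\pi,\chi)\in\cR_0$ and $\pi$ non-CM, is thin. Suppose that it is not.

Choose a flat $\mathcal F=\epsilon_0\widehat Z$, with $Z=X/X_0$ of minimal rank, such that $\mathcal E\cap\mathcal F$ is not thin. Then $N$ is trivial on $X_0$, since otherwise $\mathcal F$ would be thin. By minimality and Lemma \ref{lemmamonsky}, every subset of $\mathcal E\cap\mathcal F$ which is not thin is Zariski dense in $\mathcal F\cong\widehat Z$. Enlarge $\cO$ to contain the values of $\epsilon_0$, map $\Lambda$ to $\Lambda_Z$ by $[x]\mapsto\epsilon_0(x)[x]$, and put $\TT_Z=\TT\otimes_\Lambda\Lambda_Z$. We write $Z$ additively.

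Let $\KK_0$ be the field generated by $\mu_{p^\infty}$, the fields $\tau(F)$ and the values of $\omega$. By (F1), ${\rm Aut}(\CC/\KK_0)$ acts on each $\cR_n$. It preserves $\chi|_X$ and the property of being non-CM. For each element of $\mathcal E\cap\mathcal F$ choose a non-CM pair in $\cR_0$ above it and enumerate its orbit. The length $r$ of the orbit is bounded, and the enumeration is a point of the $r$-th tensor power of $\TT_Z$ over $\Lambda_Z$. A finite union of thin sets is thin. So, on a subset of $\mathcal E\cap\mathcal F$ which is not thin, $r$ is constant and these points factor through the quotient $\II$ of the tensor power by one minimal prime. Denote this set of points of $\II$ by $\mathcal P$. By Zariski density $\Lambda_Z$ injects into $\II$, so we can embed $\II$ in $\overline\Lambda_Z$. Let $\phi_1,\dots,\phi_r\colon\TT\to\II$ be the structure maps.

Let $\cH_0\subset\cH$ be the subring generated over $\Z$ by the $T_v$ and by the $U_a$ with $0\neq a\in\cO_F$. It spans $\cH$ over $\Lambda$. For $t\in\cH_0$, $(\pi,\chi)\in\cR_n$ and $\sigma\in{\rm Aut}(\CC/\KK_0)$, the number $\lambda_{\pi,\chi}(t)$ is algebraic and
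\begin{equation}\label{eqconj}
\lambda_{\pi^\sigma,\sigma\chi}(t)=\sigma\lambda_{\pi,\chi}(t).
\end{equation}
So the values of $\sum_i\phi_i(t)$ on $\mathcal P$ lie in $\KK_0$. By (F1) and (F2) they have a common denominator and bounded conjugates. Proposition \ref{proprigid} gives
\begin{equation}\label{eqexp}
\sum_{i=1}^r\phi_i(t)=\sum_jc_j[s_j]
\end{equation}
with non-zero $c_j\in\overline\Q_p$ and distinct $s_j\in w^{-1}Z$, which depend on $t$.

Extend $N\colon Z\to1+p^2\Z_p$ to a homomorphism $\nu\colon Z_\Q\to\overline\Z_p^\times$ and put $\beta_j=\nu(s_j)$. For $n\geqslant1$ and a locally constant character $\epsilon$ of $Z_\Q$, choose a $\overline\Z_p$-algebra homomorphism $P_{n,\epsilon}\colon\overline\Lambda_Z\to\overline\Z_p$ which is continuous on $\Lambda_Z$ and sends $[s]$ to $\nu(s)^n\epsilon(s)$. It exists by integrality. By Proposition \ref{prophida}, $P_{n,\epsilon}\circ\phi_i=\lambda_{\pi_i,\chi_i}$ for some $(\pi_i,\chi_i)\in\cR_n$ depending on $n$ and $\epsilon$. Then \eqref{eqexp} becomes
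\begin{equation}\label{eqspecial}
\sum_{i=1}^r\lambda_{\pi_i,\chi_i}(t)=\sum_jc_j\beta_j^n\epsilon(s_j).
\end{equation}
By linear independence of characters we can solve for the terms on the right:
\begin{itemize}
\item[$(*)$] each $c_j\beta_j^n$ is a linear combination of the left sides of \eqref{eqspecial} for finitely many $\epsilon$, with coefficients in $\Q(\mu_{p^\infty})$. The characters and the coefficients do not depend on $n$.
\end{itemize}

\begin{lemma}\label{lemmafield}
There is a finite extension $\KK_1$ of $\KK_0$ which contains the $c_j$ and the $\beta_j$ for all $t\in\cH_0$.
\end{lemma}

\begin{proof}
By $(*)$ for $n=1$ and $n=2$, all $c_j$ and $\beta_j$ are algebraic. Choose $t_1=U_p,t_2,\dots,t_l\in\cH_0$ which span $\TT$ over $\Lambda$. Let $\KK_1$ be generated over $\KK_0$ by the $c_j$ and $\beta_j$ of the monomials of degree at most $r$ in $t_1,\dots,t_l$.

Fix $n$, $\epsilon$ and $\sigma\in{\rm Aut}(\CC/\KK_1)$, and write $\lambda_i=\lambda_{\pi_i,\chi_i}$. By \eqref{eqspecial}, $\sigma$ fixes all power sums of degree at most $r$ of the $r$ vectors $(\lambda_i(t_1),\dots,\lambda_i(t_l))$. So there is a permutation $i\mapsto i'$ such that $\sigma\lambda_i$ and $\lambda_{i'}$ agree on $t_1,\dots,t_l$. By \eqref{eqconj}, the system $\lambda_{\pi_i^\sigma,\sigma\chi_i}$ takes the unit value $\lambda_{i'}(U_p)$ on $U_p$. It is therefore a point of $\TT$, by Proposition \ref{prophida}. It agrees with $\lambda_{i'}$ on $\Lambda$ and on $t_1,\dots,t_l$, so it is equal to $\lambda_{i'}$. Hence the left side of \eqref{eqspecial} lies in $\KK_1$ for every $t\in\cH_0$. The lemma follows from $(*)$.
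\end{proof}

Fix a non-empty compact open subset $\mathcal U$ of the image of the cyclotomic character $G_F\to\Z_p^\times$ which contains no root of unity.

\begin{lemma}\label{lemmaweil}
There is an integer $m_0\geqslant1$ with the following property. If $v\nmid p\n$, $q_v\in\mathcal U$ and $t=T_v^2$, then the numbers $\beta_j^w$ take at most $m_0$ distinct values.
\end{lemma}

\begin{proof}
Let $\iota\in{\rm Gal}(\overline\Q/\Q)$ be any complex conjugation. It inverts the roots of unity. By (F1) and (F2) it multiplies the left side of \eqref{eqspecial} by $\omega(v)^{-2}$. So
\[
\sum_j\iota(c_j)\iota(\beta_j)^n\epsilon(-s_j)=\omega(v)^{-2}\sum_jc_j\beta_j^n\epsilon(s_j)
\]
for all $n$ and $\epsilon$. It follows that $-s_j$ is one of the exponents and that $\iota(\beta_j)=\nu(-s_j)=\beta_j^{-1}$. Thus all conjugates of $\beta_j$ have absolute value $1$.

By (F1) and $(*)$, the numbers $c_j(q_v^2\beta_j)^n$ have a common denominator as $n\to\infty$. So $q_v^2\beta_j$ is an algebraic integer, and so is its conjugate $q_v^2\beta_j^{-1}$. Let $\ell$ be the residue characteristic of $v$ and put $d_1=[\KK_1:\Q(\mu_{p^\infty})]$. Then $\beta_j$ is a unit away from $\ell$. At a place of $\KK_1$ above $\ell$ its valuation, normalized to be $1$ on $\ell$, lies in $[-2d,2d]$ and has denominator at most $d_1$. The number of these places is at most $d_1$ times the index in $\Z_p^\times$ of the closed subgroup generated by $q_v$. This index is bounded on $\mathcal U$.

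So there are boundedly many possibilities for the valuations of $\beta_j$. If $\beta_j$ and $\beta_{j'}$ have the same valuations, their quotient is a root of unity by Kronecker's theorem. Then $\beta_j^w=\beta_{j'}^w$, because both lie in the torsion-free group $N(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
It remains to reach a contradiction. There are finitely many non-trivial quadratic characters $\eta$ unramified at the primes not dividing $p\n$. The points of $\mathcal P$ are non-CM. So, by strong multiplicity one, for each $\eta$ and each $i$ there is $v$ with $\eta(v)=-1$ and $\phi_i(T_v)\neq0$. The product of these elements of $\II$ divides a non-zero element $A_0\in\Lambda_Z$. Since $\widehat Z$ is Zariski dense, we can fix $\epsilon$ such that
\[
P_{nw,\epsilon}(A_0)\neq0\quad\text{for }2\leqslant n\leqslant2m_0+2.
\]
For these $n$ the forms attached to $P_{nw,\epsilon}\circ\phi_i$ are non-CM. Let $\rho_{n,i}$ be their Galois representations and put
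\[
\psi_n(g)=\sum_{i=1}^r\frac{({\rm tr}\,\rho_{n,i}(g))^2}{\det\rho_{n,i}(g)}\qquad(g\in G_F).
\]
By \eqref{eqspecial} for $t=T_v^2$ we have $\psi_n({\rm Frob}_v)=\omega(v)^{-1}\sum_jc_j\epsilon(s_j)(\beta_j^w)^n$. If $q_v\in\mathcal U$, this is a combination of at most $m_0$ geometric progressions in $n$, by Lemma \ref{lemmaweil}. Hence
\begin{equation}\label{eqhankel}
\det\bigl(\psi_{a+b}(g)\bigr)_{1\leqslant a,b\leqslant m_0+1}=0
\end{equation}
for $g={\rm Frob}_v$. By the Chebotarev density theorem, \eqref{eqhankel} holds on a non-empty open subset of $G_F$.

List the projectivizations of the $\rho_{n,i}$ up to isomorphism, without repetitions. By (F3) and Goursat's lemma, the image of $G_F$ is Zariski dense in the corresponding product of copies of $\PGL_2$. This product is connected, so the image of every non-empty open subset of $G_F$ is Zariski dense as well. Thus \eqref{eqhankel} holds on the whole product. Projectivizations with different $n$ are not isomorphic, because the adjoint representations have different Hodge--Tate weights at $\tau\in I$. So the $\psi_n$ are non-constant functions of pairwise disjoint sets of factors, and they are algebraically independent. But the determinant in \eqref{eqhankel} is a non-zero polynomial in the $\psi_n$. This contradiction shows that $\mathcal E$ is thin.
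\end{proof}

\section{Finiteness in one variable}
In this section we deduce Corollary \ref{corfamily} and Theorem \ref{thmfinite}. Both rest on the following consequence of Theorem \ref{thmmain}.

\begin{lemma}\label{lemmaline}
Let $\chi_0$ be a character of $\cO_\Sigma^\times$ of finite order. There are only finitely many $(\pi,\chi)\in\cR$ such that $\pi$ is non-CM and $\chi\chi_0^{-1}$ factors through $N$ on $\cO_\Sigma^\times$.
\end{lemma}

\begin{proof}
Replacing the $u_j$ of Theorem \ref{thmmain} by powers, we may assume that $\chi_0(u_j)=1$. Write $\chi=\chi_0\cdot(\epsilon\circ N)$ on $\cO_\Sigma^\times$. By part (2), $\epsilon$ is trivial on some $N(u_j)$. This element has infinite order, so it topologically generates an open subgroup of $\Z_p^\times$. There are therefore finitely many possibilities for $\epsilon$, and we conclude by part (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corfamily}]
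By Lemma \ref{lemmaline} infinitely many of the specializations are CM. Only finitely many quadratic characters are unramified at the primes not dividing $p\n$, so infinitely many of the specializations have the same $\eta$. If $\eta(v)=-1$, then $a_v$ vanishes at infinitely many points of $\II$. A non-zero element of $\II$ divides a non-zero element of $\Z_p[[T]]$, and so has finitely many zeros by the Weierstrass preparation theorem. Hence $a_v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmfinite}]
We may assume that $\n$ is prime to $\p$. Choose the $p$-adic structure on $\CC$ so that the embedding of weight one induces $\p$. It is the only embedding which does so, because $F_\p=\Q_p$. Thus \eqref{eqweight} holds for $\Sigma=\{\p\}$. Since $d\geqslant2$, there is a totally positive unit of infinite order congruent to $1$ modulo $\n$. It topologically generates an open subgroup of $\cO_{F_\p}^\times=\Z_p^\times$. So the narrow ray class group modulo $\n\p^\infty$ is finite, and only finitely many central characters occur. Fix one of them. Every form in the statement has a refinement, and $N$ is the identity of $\Q_p$. The theorem follows from Lemma \ref{lemmaline} with $\chi_0=1$.
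\end{proof}

\end{document}
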